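\documentclass[11pt]{article}
\renewcommand{\baselinestretch}{1.15}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{examples}{Examples}
\newenvironment{items}{\begin{enumerate}\renewcommand{\labelenumi}{\rm(\roman{enumi})}}{\end{enumerate}}

\newcommand{\comps}{{\mathbb C}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\posints}{{\mathbb N}}
\newcommand{\free}{{\mathbb F}}
\newcommand{\tensor}{\otimes}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\Hilbert}{{\mathfrak H}}
\newcommand{\K}{{\mathfrak K}}
\newcommand{\WAP}{\mathcal{WAP}}
\newcommand{\LUC}{\mathcal{LUC}}
\newcommand{\sgn}{\operatorname{sgn}}
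\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dg}{\operatorname{dg}}
\newcommand{\db}{\operatorname{db}}

\title{A non-amenable, locally compact group \\ has bounded cohomology \\ in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a locally compact group, and let $n \in \posints$. We prove that, if $\mathcal{H}^n(L^1(G),E^\ast)$ vanishes for all Banach $L^1(G)$-bimodules $E$, then $G$ is amenable; for $n=1$, this is a theorem of B.\ E.\ Johnson. In fact, a non-amenable group carries an explicit non-zero bounded cohomology class with dual coefficients in each degree. The bounded-cohomological dimension of a group is therefore either zero or infinite, which answers a question of N.\ Monod. The same classes show that $L^1(G)$ has infinite global dimension whenever $G$ is not compact. They also show that, unless $G$ is amenable, the dual Banach algebras $M(G)$ and $\WAP(G)^\ast$ have non-zero normal cohomology in all degrees.
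\end{abstract}

\section*{Introduction}

The theory of amenable Banach algebras began with the following result of B.\ E.\ Johnson (\cite{Joh}): a locally compact group $G$ is amenable precisely when $\mathcal{H}^1(L^1(G),E^\ast) = \{0\}$ for each Banach $L^1(G)$-bimodule $E$. The condition makes sense in every degree. Following A.\ L.\ T.\ Paterson (\cite{Pat2}), one calls a Banach algebra $\A$ \emph{$n$-amenable} if $\mathcal{H}^n(\A,E^\ast) = \{0\}$ for all $E$. These conditions can be expressed through higher-dimensional virtual diagonals (\cite{EK}, \cite{Pat2}), and for general Banach algebras they become strictly weaker as $n$ grows. It is natural to ask which groups they single out.

In the language of bounded cohomology, this asks for the \emph{bounded-cohomological dimension} of $G$, the supremum of the degrees in which $G$ has non-zero bounded cohomology with coefficients in some dual module. Amenable groups have dimension zero. The free group $\free_2$ has non-zero bounded cohomology in degree two (\cite{Joh}) and in degree three (\cite{Som}). N.\ Monod extended the lower bound three to all groups that contain $\free_2$ in a measure-theoretic sense (\cite{Mon2}), and by a theorem of D.\ Gaboriau and R.\ Lyons (\cite{GL}) these are all countable, non-amenable groups. Examples of infinite dimension can be built from products (see, for instance, \cite{Loh}). In \cite[Section 5]{Mon2}, Monod asked if the dimension can take a value other than $0$ and $\infty$. To our knowledge, this has remained open, and so has the value of the dimension for $\free_2$.

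There is a parallel problem for modules that need not be dual, namely to compute the global dimension of $L^1(G)$ in the sense of A.\ Ya.\ Helemski\u{\i} (\cite{Hel}). It is at most two for compact $G$, and M.\ V.\ Sheinberg showed that it is infinite for amenable, non-compact $G$ (\cite{She}).

A third version of the problem arises for dual Banach algebras. V.\ Runde proved that the measure algebra $M(G)$ is Connes-amenable if and only if $G$ is amenable, and that it then has a normal, virtual diagonal (\cite{Run2}, \cite{Run3}). The dual $\WAP(G)^\ast$ of the weakly almost periodic functions is Connes-amenable for the same groups, but Runde discovered that it may fail to have such a diagonal (\cite{Run4}). Connes-amenability is a condition in degree one, whereas a normal, virtual diagonal trivializes the normal cocycles of all degrees. One is thus led to ask what the vanishing of normal cohomology in a higher degree says about $G$.

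In this paper, we settle all three problems by means of one family of cocycles. Suppose that a group acts on a locally compact space without preserving a probability measure. We write down a bounded cocycle of degree $n$ and norm $n+1$, and we show that its distance from the coboundaries is exactly $n+1$ (Theorem \ref{mainthm}). It follows that the bounded-cohomological dimension of a non-amenable group is infinite (Corollary \ref{dimcor}) and that an $n$-amenable group algebra is amenable (Theorem \ref{namthm}). It also follows that $L^1(G)$ has infinite global dimension for every non-compact $G$ (Theorem \ref{dgthm}), and that neither $M(G)$ nor $\WAP(G)^\ast$ satisfies any higher version of Connes-amenability unless $G$ is amenable (Theorem \ref{connesthm}).

In degree one, our cocycle is the one used by Johnson. The new step is Proposition \ref{sepprop}: if a measure is attached equivariantly to each face of an $n$-simplex in the group, then, for a suitable simplex, these $n+1$ measures have almost no common part. Its proof uses a random walk, the ergodic theorem of Alaoglu and Birkhoff, and iterated weak limits of the kind familiar from Ramsey arguments in Banach space theory. The proposition yields a labeling of the space by $0, \ldots, n$, and we conclude with the orientation cochain from the usual cohomological proof of Sperner's lemma.

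\section{$n$-amenability and bounded cohomology}

We begin by fixing notation for the two cohomology theories involved; our references are \cite{Joh} and \cite{Hel} for the first and \cite{Mon1} for the second.

Let $\A$ be a Banach algebra, and let $E$ be a Banach $\A$-bimodule. An \emph{$n$-cochain} is a bounded, $n$-linear map from $\A^n$ to $E$; for $n=0$, it is an element of $E$. The coboundary of an $(n-1)$-cochain $\Psi$ is given by
\begin{multline*}
  (\delta \Psi)(a_1, \ldots, a_n) := a_1 \cdot \Psi(a_2, \ldots, a_n) + \sum_{j=1}^{n-1} (-1)^j \Psi(a_1, \ldots, a_j a_{j+1}, \ldots, a_n) \\
  + (-1)^n \Psi(a_1, \ldots, a_{n-1}) \cdot a_n,
\end{multline*}
and $\mathcal{H}^n(\A,E)$ is the space of $n$-cocycles modulo coboundaries.

\begin{definition}
Let $n \in \posints$. A Banach algebra $\A$ is called \emph{$n$-amenable} if $\mathcal{H}^n(\A,E^\ast) = \{0\}$ for every Banach $\A$-bimodule $E$.
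\end{definition}

\begin{remarks}
1. Thus, $1$-amenability is amenability. By reduction of dimension (\cite[Section 1]{Joh}), an $n$-amenable Banach algebra is $(n+1)$-amenable.

2. The $n$-th tensor power of the algebra of upper triangular $2 \times 2$ matrices is $(n+1)$-amenable, but not $n$-amenable.

3. The \emph{bidimension} $\db \A$ is the supremum of those $n$ for which $\mathcal{H}^n(\A,E) \neq \{0\}$ for some Banach $\A$-bimodule $E$. The \emph{global dimension} $\dg \A \leq \db \A$ is obtained by admitting only the bimodules $E = \mathcal{B}(X,Y)$, where $X$ and $Y$ are left Banach $\A$-modules.
\end{remarks}

Given a tuple $g = (g_0, \ldots, g_n)$ and $i \in \{0, \ldots, n\}$, we write $g^i$ for the $n$-tuple obtained by deleting $g_i$.

Let a group $\Gamma$ act on a Banach space $V$ by linear isometries. A map $c \colon \Gamma^n \to V$ is \emph{equivariant} if $c(hx_1, \ldots, hx_n) = h\, c(x_1, \ldots, x_n)$ for all $h, x_1, \ldots, x_n \in \Gamma$. Its coboundary is
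\[
  (dc)(g) := \sum_{i=0}^n (-1)^i c(g^i) \qquad (g \in \Gamma^{n+1}).
\]
For a locally compact group $G$, the bounded, norm continuous, equivariant maps $G^{n+1} \to V$ form a complex, whose $n$-th cohomology is the \emph{continuous bounded cohomology} $H^n_{\mathrm{cb}}(G,V)$. The supremum norm induces a seminorm on it.

\begin{definition}
Let $G$ be a second countable, locally compact group. The \emph{bounded-cohomological dimension} of $G$ is the supremum of those $n \geq 0$ such that $H^n_{\mathrm{cb}}(G,E^\ast) \neq \{0\}$ for some separable Banach space $E$ with a continuous, isometric action of $G$.
\end{definition}

Amenable groups have dimension zero (\cite[Section 7.5]{Mon1}).

For a locally compact Hausdorff space $\Omega$, let $M(\Omega) = \mathcal{C}_0(\Omega)^\ast$ denote the complex Radon measures on $\Omega$, and let $M(\Omega)^+$ denote the positive ones. All measures on such spaces, including product measures, are understood to be Radon measures. We shall be concerned with actions that have no invariant probability measure.

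\begin{examples}
1. A non-compact, locally compact group $G$ acts on $\Omega = G$ by left translation, and there is no invariant probability measure.

2. Every non-amenable, locally compact group $G$ acts continuously on a non-empty, \emph{compact} space $\Omega$ with no invariant probability measure. Indeed, let $\LUC(G)$ be the $C^\ast$-algebra of those bounded, continuous functions on $G$ whose left translates depend norm continuously on the translating element. It has no left invariant state (\cite{Pat1}), so that we may take its character space for $\Omega$.

If $G$ is second countable, $\Omega$ can be chosen metrizable. To see this, note that, by compactness of the state space, there are $f_1, \ldots, f_k \in \LUC(G)$ and $g_1, \ldots, g_k \in G$ such that no state vanishes on all of the functions $g_j f_j - f_j$. The unital $C^\ast$-algebra generated by the left translates of $f_1, \ldots, f_k$ is then separable and has no invariant state.
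\end{examples}

\section{Equivariant families of measures}

By a \emph{Hilbert lattice}, we mean a real Hilbert space $\K$ which is a Banach lattice such that $\langle a, b \rangle \geq 0$ for all $a$ and $b$ in the positive cone $\K^+$. The cone is weakly closed, and $0 \leq a \leq b$ implies $\| a \|^2 \leq \langle a, b \rangle$. Let $[\posints]^n$ denote the set of strictly increasing $n$-tuples of positive integers.

\begin{lemma} \label{meetlem}
Let $\K$ be a Hilbert lattice, let $n \in \posints$, and let $f$ be a map from $[\posints]^n$ into the closed unit ball of $\K$ with positive values. Suppose that
\begin{equation} \label{nulleq}
  \lim_{k \to \infty} \sup \{ \langle f(t), f(s) \rangle : t \in [\posints]^n, \, \min t \geq k \} = 0 \qquad (s \in [\posints]^n).
\end{equation}
Then
\[
  \inf \{ \| f(t^0) \wedge \cdots \wedge f(t^n) \| : t \in [\posints]^{n+1} \} = 0.
\]
\end{lemma}

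\begin{proof}
Fix a free ultrafilter $\mathcal{U}$ on $\posints$. Set $f_n := f$ and, for $j = n, \ldots, 1$, define
\[
  f_{j-1}(t) := \text{weak-}\lim_{r \in \mathcal{U}} f_j(t,r) \qquad (t \in [\posints]^{j-1}).
\]
All these vectors are positive, have norm at most one, and belong to the closed linear span of the range of $f$. The last of them, $f_0$, is a single vector. By (\ref{nulleq}), it is orthogonal to each $f(s)$, so that $f_0 = 0$.

For $j = 0, \ldots, n$, let
\[
  u_j(t) := f_j(t^0) \wedge \cdots \wedge f_j(t^j) \qquad (t \in [\posints]^{j+1}),
\]
and let $\alpha_j := \inf_t \| u_j(t) \|$. Since $\alpha_0 = 0$, it is sufficient to show that $\alpha_j^2 \leq \alpha_{j-1}$ for $j = 1, \ldots, n$.

Fix $t = (t_0, \ldots, t_{j-1}) \in [\posints]^j$. For $r > t_{j-1}$, we have
\[
  0 \leq u_j(t,r) \leq f_j(t) \qquad\text{and}\qquad u_j(t,r) \leq f_j(t^i,r) \quad (i = 0, \ldots, j-1).
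\]
Let $w$ be the weak limit of $u_j(t,r)$ along $\mathcal{U}$. The second set of inequalities yields $0 \leq w \leq f_{j-1}(t^i)$ for $i = 0, \ldots, j-1$, i.e., $0 \leq w \leq u_{j-1}(t)$. From the first one, we then obtain that
\[
  \alpha_j^2 \leq \lim_{r \in \mathcal{U}} \| u_j(t,r) \|^2 \leq \lim_{r \in \mathcal{U}} \langle u_j(t,r), f_j(t) \rangle = \langle w, f_j(t) \rangle \leq \| u_{j-1}(t) \|.
\]
Taking the infimum over $t$ finishes the proof.
\end{proof}

To apply Lemma \ref{meetlem} to measures, we pass to their square roots in the standard way. Let $\Omega$ be a locally compact Hausdorff space. For $\mu, \nu \in M(\Omega)^+$ with $\mu \ll \nu$, the map
\[
  L^2_\reals(\mu) \to L^2_\reals(\nu), \quad \xi \mapsto \xi \left( \frac{d\mu}{d\nu} \right)^{1/2}
\]
is an isometric lattice homomorphism, and these maps are compatible with one another. Let $\Hilbert(\Omega)$ be the inductive limit, and write $\xi \sqrt{\mu}$ for the image of $\xi \in L^2_\reals(\mu)$. Each sequence in $\Hilbert(\Omega)$ lies in a single space $L^2_\reals(\mu)$, so that $\Hilbert(\Omega)$ is complete and thus a Hilbert lattice. Note that $\| \sqrt{\mu} \|^2 = \| \mu \|$.

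If a group $\Gamma$ acts on $\Omega$ by homeomorphisms, then it acts on $\Hilbert(\Omega)$ by orthogonal lattice automorphisms through
\[
  g (\xi \sqrt{\mu}) := (\xi \circ g^{-1}) \sqrt{g\mu}.
\]

The next lemma is an instance of the Alaoglu--Birkhoff theorem (\cite{AB}). It is the only place where we use the absence of an invariant measure.

\begin{lemma} \label{ablem}
Let a group $\Gamma$ act on a locally compact Hausdorff space $\Omega$ by homeomorphisms with no invariant probability measure. Then, for each $\zeta \in \Hilbert(\Omega)$ and each $\epsilon > 0$, there is a finitely supported probability measure $p$ on $\Gamma$ such that
\[
  \Big\| \sum_{h \in \Gamma} p(h) \, h^{-1} \zeta \Big\| \leq \epsilon.
\]
\end{lemma}

\begin{proof}
The closed convex hull of $\Gamma \zeta$ has a unique element $\xi\sqrt{\mu}$ of minimal norm, which must be invariant. The finite measure $\xi^2 \mu$ is then invariant as well and therefore zero.
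\end{proof}

\begin{proposition} \label{sepprop}
Let a group $\Gamma$ act on a locally compact Hausdorff space $\Omega$ by homeomorphisms with no invariant probability measure. Let $n \in \posints$, let $m \colon \Gamma^n \to M(\Omega)^+$ be bounded and equivariant, and let $\epsilon > 0$. Then there are $g \in \Gamma^{n+1}$ and a partition of $\Omega$ into Borel sets $Z_0, \ldots, Z_n$ such that
\[
  \sum_{i=0}^n m(g^i)(Z_i) < \epsilon.
\]
\end{proposition}

\begin{proof}
We may suppose that $\| m(x) \| \leq 1$ for all $x \in \Gamma^n$. Then $F(x) := \sqrt{m(x)}$ defines an equivariant map from $\Gamma^n$ into the positive part of the unit ball of $\Hilbert(\Omega)$.

We first choose finite sets $S_0 \subset S_1 \subset \cdots$ in $\Gamma$ and finitely supported probability measures $p_1, p_2, \ldots$ on $\Gamma$. Let $S_0 := \{ e \}$. Given $S_{k-1}$, set
\[
  \zeta_k := \sum_{x \in S_{k-1}} \, \sum_{y \in S_{k-1}^n} x^{-1} F(y),
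\]
where $y$ ranges over all $n$-tuples from $S_{k-1}$. Use Lemma \ref{ablem} to find $p_k$ such that
\begin{equation} \label{pkeq}
  \Big\| \sum_{h \in \Gamma} p_k(h) \, h^{-1} \zeta_k \Big\| \leq \frac{1}{k},
\end{equation}
and let $S_k := S_{k-1} \cup S_{k-1} \supp(p_k)$.

Equip $X := \prod_{k=1}^\infty \supp(p_k)$ with the product of the measures $p_k$, write $\mathbb{E}$ for the integral over $X$, and let $h_k$ be the $k$-th coordinate. Set $x_0 := e$ and $x_k := h_1 \cdots h_k$. Then $x_0, \ldots, x_k$ take their values in $S_k$. With the pointwise order, $\K := L^2(X,\Hilbert(\Omega))$ is a Hilbert lattice, and
\[
  f(t) := F(x_{t_1}, \ldots, x_{t_n}) \qquad (t = (t_1, \ldots, t_n) \in [\posints]^n)
\]
is a positive, simple function in its closed unit ball.

We claim that $f$ satisfies (\ref{nulleq}). Let $s, t \in [\posints]^n$ be such that $k := t_1 > \max s$. By equivariance, $f(t) = x_{k-1} h_k v$, where
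\[
  v := F(e, x_k^{-1} x_{t_2}, \ldots, x_k^{-1} x_{t_n}).
\]
Note that $v$ depends only on the coordinates $h_j$ with $j > k$ and thus is independent of $h_k$. Moreover, $v \geq 0$, and $0 \leq x_{k-1}^{-1} f(s) \leq \zeta_k$ holds at each point of $X$ by the definition of $\zeta_k$. Hence, (\ref{pkeq}) gives
\begin{align*}
  \langle f(t), f(s) \rangle & = \mathbb{E} \langle v, h_k^{-1} x_{k-1}^{-1} f(s) \rangle \\
  & \leq \mathbb{E} \langle v, h_k^{-1} \zeta_k \rangle \\
  & = \Big\langle \mathbb{E} v, \sum_{h \in \Gamma} p_k(h) \, h^{-1} \zeta_k \Big\rangle \leq \frac{1}{k},
\end{align*}
as claimed.

By Lemma \ref{meetlem}, there is $t = (t_0, \ldots, t_n) \in [\posints]^{n+1}$ with $\| f(t^0) \wedge \cdots \wedge f(t^n) \|^2 < \epsilon$. Evaluating $(x_{t_0}, \ldots, x_{t_n})$ at a suitable point of $X$, we obtain $g \in \Gamma^{n+1}$ such that
\[
  \| F(g^0) \wedge \cdots \wedge F(g^n) \|^2 < \epsilon.
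\]
Let $\mu := \sum_i m(g^i)$, and let $\phi_i$ be a Borel density of $m(g^i)$ with respect to $\mu$. Let $Z_i$ consist of those $\omega \in \Omega$ for which $i$ is the least index with $\phi_i(\omega) = \min_j \phi_j(\omega)$. Then
\[
  \sum_{i=0}^n m(g^i)(Z_i) = \int_\Omega \min_j \phi_j \, d\mu = \| F(g^0) \wedge \cdots \wedge F(g^n) \|^2 < \epsilon. \qedhere
\]
\end{proof}

\section{A non-trivial cocycle in each degree}

Let $\Omega$ be a non-empty, locally compact Hausdorff space. For $k \geq 0$, let $\pi_i \colon \Omega^{k+1} \to \Omega^k$ be the map $\omega \mapsto \omega^i$, and set
\[
  \partial := \sum_{i=0}^k (-1)^i (\pi_i)_\ast \colon M(\Omega^{k+1}) \to M(\Omega^k).
\]
Here, $\Omega^0$ is a point, so that $\partial \colon M(\Omega) \to \comps$ is the total mass. As usual, $\partial \circ \partial = 0$. For $n \in \posints$, let
\[
  V_n(\Omega) := \{ \rho \in M(\Omega^n) : \partial \rho = 0 \}.
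\]
This is a norm closed subspace of $M(\Omega^n)$. If $\Omega$ is compact, then $\partial$ is $w^\ast$-continuous, and $V_n(\Omega)$ is $w^\ast$-closed.

For $\rho \in M(\Omega^n)$, we denote by $\hat{\rho} \in M(\Omega)^+$ the sum of the images of $|\rho|$ under the $n$ coordinate projections.

\begin{lemma} \label{spernerlem}
Let $n \in \posints$, and let $Z_0, \ldots, Z_n$ be a partition of $\Omega$ into Borel sets. Then there is a linear functional $\Lambda$ on $V_n(\Omega)$ with the following properties:
\begin{items}
\item $\| \Lambda \| \leq \frac{1}{n+1}$;
\item $|\Lambda(\rho)| \leq \hat{\rho}(Z_i)$ for all $\rho \in V_n(\Omega)$ and $i = 0, \ldots, n$;
\item for any probability measures $\nu_0, \ldots, \nu_n$ on $\Omega$, we have
\[
  \Lambda(\partial(\nu_0 \tensor \cdots \tensor \nu_n)) \geq 2 \, \nu_0(Z_0) \cdots \nu_n(Z_n) - 1.
\]
\end{items}
\end{lemma}

\begin{proof}
For $l \in \{0, \ldots, n\}^{n+1}$, let $\sgn(l)$ be the sign of $l$ if $l$ is a permutation, and let $\sgn(l) := 0$ otherwise. Then
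\begin{equation} \label{sgneq}
  \sum_{k=0}^{n+1} (-1)^k \sgn(l^k) = 0 \qquad (l \in \{0, \ldots, n\}^{n+2}),
\end{equation}
because the left hand side is an alternating function of $n+2$ arguments, two of which must coincide.

Let $\ell \colon \Omega \to \{0, \ldots, n\}$ take the value $i$ on $Z_i$, and define bounded Borel functions $D_0, \ldots, D_n$ on $\Omega^n$ through
\[
  D_i(\omega_1, \ldots, \omega_n) := \sgn(i, \ell(\omega_1), \ldots, \ell(\omega_n)).
\]
Fix $i$ and $j$, and let $\psi(\omega_1, \ldots, \omega_{n-1}) := \sgn(i,j,\ell(\omega_1), \ldots, \ell(\omega_{n-1}))$. Applying (\ref{sgneq}) to the tuple $(i,j,\ell(\omega_1), \ldots, \ell(\omega_n))$, we see that
\[
  D_i - D_j = \sum_{k=0}^{n-1} (-1)^k \, \psi \circ \pi_k.
\]
Consequently, $\int (D_i - D_j) \, d\rho = \int \psi \, d(\partial\rho) = 0$ for $\rho \in V_n(\Omega)$. We may thus define
\[
  \Lambda(\rho) := \int_{\Omega^n} D_i \, d\rho \qquad (\rho \in V_n(\Omega)),
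\]
independently of $i$.

(i): The function $D_i$ is non-zero only at points whose labels are exactly the elements of $\{0, \ldots, n\} \setminus \{ i \}$. Hence, $|D_0 + \cdots + D_n| \leq 1$ holds, and $(n+1) |\Lambda(\rho)| \leq \| \rho \|$.

(ii): Given $i$, choose $j \neq i$. Then $D_j(\omega_1, \ldots, \omega_n) = 0$ unless one of $\omega_1, \ldots, \omega_n$ lies in $Z_i$. It follows that $|\Lambda(\rho)| \leq \int |D_j| \, d|\rho| \leq \hat{\rho}(Z_i)$.

(iii): Applied to the tuple $(0, \ell(\omega_0), \ldots, \ell(\omega_n))$, identity (\ref{sgneq}) says that
\[
  \sum_{k=0}^n (-1)^k D_0(\omega^k) = \sgn(\ell(\omega_0), \ldots, \ell(\omega_n)) \qquad (\omega \in \Omega^{n+1}).
\]
The integral of this function with respect to $\nu_0 \tensor \cdots \tensor \nu_n$ is $\Lambda(\partial(\nu_0 \tensor \cdots \tensor \nu_n))$. The function equals $1$ on $Z_0 \times \cdots \times Z_n$ and is at least $-1$ elsewhere.
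\end{proof}

Now let a group $\Gamma$ act on $\Omega$ by homeomorphisms. The diagonal action on $M(\Omega^n)$ is isometric and commutes with $\partial$, so that it leaves $V_n(\Omega)$ invariant. For a probability measure $\nu$ on $\Omega$, define
\[
  J_n^\nu \colon \Gamma^{n+1} \to V_n(\Omega), \quad (g_0, \ldots, g_n) \mapsto \partial(g_0 \nu \tensor \cdots \tensor g_n \nu).
\]
This map is equivariant and of norm at most $n+1$. We have $J_n^\nu = db$, where $b(x_1, \ldots, x_n) := x_1 \nu \tensor \cdots \tensor x_n \nu$, so that $J_n^\nu$ is a cocycle. Of course, $b$ does not take its values in $V_n(\Omega)$.

We come to the central result of the paper. It requires no topology on $\Gamma$.

\begin{theorem} \label{mainthm}
Let a group $\Gamma$ act on a non-empty, locally compact Hausdorff space $\Omega$ by homeomorphisms with no invariant probability measure. Let $\nu$ be a probability measure on $\Omega$, and let $n \in \posints$. Then
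\[
  \sup_{g \in \Gamma^{n+1}} \| J_n^\nu(g) - (dc)(g) \| \geq n+1
\]
holds for every bounded, equivariant map $c \colon \Gamma^n \to V_n(\Omega)$.
\end{theorem}

\begin{proof}
The map
\[
  m \colon \Gamma^n \to M(\Omega)^+, \quad x = (x_1, \ldots, x_n) \mapsto \widehat{c(x)} + x_1 \nu + \cdots + x_n \nu
\]
is bounded and equivariant. Let $\epsilon \in (0,1)$. Choose $g$ and $Z_0, \ldots, Z_n$ according to Proposition \ref{sepprop}, and let $\Lambda$ be the functional that Lemma \ref{spernerlem} associates with this partition.

By Lemma \ref{spernerlem}(ii), we have
\[
  |\Lambda((dc)(g))| \leq \sum_{i=0}^n |\Lambda(c(g^i))| \leq \sum_{i=0}^n m(g^i)(Z_i) < \epsilon.
\]
On the other hand, $g_k \nu \leq m(g^i)$ whenever $i \neq k$, so that
\[
  (g_k \nu)(\Omega \setminus Z_k) = \sum_{i \neq k} (g_k\nu)(Z_i) \leq \sum_{i \neq k} m(g^i)(Z_i) < \epsilon \qquad (k = 0, \ldots, n).
\]
Lemma \ref{spernerlem}(iii) thus yields $\Lambda(J_n^\nu(g)) \geq 2(1-\epsilon)^{n+1} - 1$. From Lemma \ref{spernerlem}(i), we conclude that
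\[
  \| J_n^\nu(g) - (dc)(g) \| \geq (n+1) \left( 2(1-\epsilon)^{n+1} - 1 - \epsilon \right).
\]
Let $\epsilon \to 0$.
\end{proof}

\begin{remark}
The hypothesis is necessary. If $\nu_0$ is an invariant probability measure, then $c(x) := \partial(\nu_0 \tensor b(x)) = b(x) - \nu_0 \tensor \partial b(x)$ lies in $V_n(\Omega)$, and $dc = J_n^\nu$. The distance of $J_n^\nu$ from the coboundaries is therefore always $0$ or $n+1$, and which case occurs does not depend on $n$.
\end{remark}

\begin{corollary} \label{dimcor}
Let $G$ be a non-amenable, locally compact group, and let $n \in \posints$. Then there is a Banach space $E$ with a continuous, isometric action of $G$ such that $H^n_{\mathrm{cb}}(G,E^\ast)$ contains a class of seminorm $n+1$. If $G$ is second countable, $E$ can be chosen separable.

In particular, the bounded-cohomological dimension of a second countable, locally compact group is zero if the group is amenable and infinite otherwise.
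\end{corollary}

\begin{proof}
Let $\Omega$ be a compact space as in the second example of Section 1. Then $V_n(\Omega)$ is the dual of a quotient $E$ of $\mathcal{C}(\Omega^n)$ by an invariant subspace. The action on $E$ is continuous, and $E$ is separable if $\Omega$ is metrizable. Let $\nu$ be the image of a probability density in $L^1(G)$ under an orbit map. Then $g \mapsto g\nu$ is norm continuous, and so is $J_n^\nu$. Now apply Theorem \ref{mainthm}.
\end{proof}

\section{The homological dimensions of $L^1(G)$}

Let a locally compact group $G$ act continuously on a locally compact Hausdorff space $\Omega$, and fix $\omega_0 \in \Omega$. Let $\chi(\mu) := \mu(G)$ be the augmentation character of $M(G)$. We turn $M(\Omega^n)$ into a Banach $M(G)$-bimodule as follows: $\mu \cdot \rho$ is the image of $\mu \tensor \rho$ under the diagonal action $G \times \Omega^n \to \Omega^n$, and $\rho \cdot \mu := \chi(\mu) \rho$. Then $\partial$ is a bimodule homomorphism, so that $V_n(\Omega)$ is a closed submodule. For compact $\Omega$, it is a $w^\ast$-closed submodule of $\mathcal{C}(\Omega^n)^\ast$ and thus a dual Banach bimodule.

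For $k \geq 1$ and $\mu_1, \ldots, \mu_k \in M(G)$, let $B_k(\mu_1, \ldots, \mu_k) \in M(\Omega^{k+1})$ be the image of $\mu_1 \tensor \cdots \tensor \mu_k$ under the map
\[
  (s_1, \ldots, s_k) \mapsto (\omega_0, s_1 \omega_0, s_1 s_2 \omega_0, \ldots, s_1 \cdots s_k \omega_0),
\]
and let $B_0$ be the point mass at $\omega_0$. Deleting the $i$-th coordinate from $B_n$ produces the $i$-th term in the formula for $\delta B_{n-1}$. Hence,
\begin{equation} \label{Teq}
  T_n := \partial \circ B_n = \delta B_{n-1}
\end{equation}
is an $n$-cocycle on $M(G)$ with values in $V_n(\Omega)$.

\begin{proposition} \label{hochprop}
Suppose that there is no invariant probability measure on $\Omega$, and let $n \in \posints$. Then the restriction of $T_n$ to $L^1(G)$ defines a non-zero element of $\mathcal{H}^n(L^1(G),V_n(\Omega))$.
\end{proposition}

\begin{proof}
We carry out the usual passage to homogeneous cochains. For $k \geq 0$, the homeomorphism
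\[
  \theta_k \colon G^{k+1} \to G^{k+1}, \quad (s_0, \ldots, s_k) \mapsto (s_0, s_0 s_1, \ldots, s_0 \cdots s_k)
\]
preserves left Haar measure, so that $(\theta_k)_\ast$ is an isometry of $L^1(G^{k+1})$ onto itself. Recall that $L^1(G^{k+1})$ is the projective tensor product of $k+1$ copies of $L^1(G)$. Each $k$-cochain $\Psi$ on $L^1(G)$ with values in $M(\Omega^n)$ therefore determines a bounded, linear map $\Psi^\sharp \colon L^1(G^{k+1}) \to M(\Omega^n)$ through
\[
  \Psi^\sharp\big((\theta_k)_\ast(a_0 \tensor \cdots \tensor a_k)\big) := a_0 \cdot \Psi(a_1, \ldots, a_k).
\]
If $\Psi$ takes its values in $V_n(\Omega)$, then so does $\Psi^\sharp$. Since $\theta_k$ turns left translation of $s_0$ into the diagonal action, $\Psi^\sharp$ commutes with the diagonal actions of $G$.

For $i < k$, the map $\pi_i \circ \theta_k$ consists of replacing the pair $s_i, s_{i+1}$ by its product and then applying $\theta_{k-1}$. The map $\pi_k \circ \theta_k$ consists of deleting $s_k$ and then applying $\theta_{k-1}$. It follows that
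\begin{equation} \label{sharpeq}
  (\delta \Psi)^\sharp = \Psi^\sharp \circ \partial,
\end{equation}
where $\partial$ now is the boundary map for the space $G$. Also, $B_{n-1}^\sharp = q_\ast$, where $q \colon G^n \to \Omega^n$ applies the orbit map $s \mapsto s\omega_0$ in each coordinate.

Assume that $T_n = \delta \Psi$ on $L^1(G)$ for an $(n-1)$-cochain $\Psi$ with values in $V_n(\Omega)$. By (\ref{Teq}) and (\ref{sharpeq}), we have $\Psi^\sharp \circ \partial = q_\ast \circ \partial$ on $L^1(G^{n+1})$. Fix a probability density $a \in L^1(G)$, write $xa$ for its left translate by $x \in G$, and let $\nu$ be the image of $a$ under the orbit map. Then
\[
  c \colon G^n \to V_n(\Omega), \quad (x_1, \ldots, x_n) \mapsto \Psi^\sharp(x_1 a \tensor \cdots \tensor x_n a)
\]
is bounded and equivariant, and
\[
  (dc)(g) = \Psi^\sharp(\partial(g_0 a \tensor \cdots \tensor g_n a)) = q_\ast(\partial(g_0 a \tensor \cdots \tensor g_n a)) = J_n^\nu(g)
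\]
holds for all $g \in G^{n+1}$. This contradicts Theorem \ref{mainthm}.
\end{proof}

Johnson's theorem now extends to all degrees:

\begin{theorem} \label{namthm}
For a locally compact group $G$, the following are equivalent:
\begin{items}
\item $G$ is amenable.
\item $L^1(G)$ is $n$-amenable for every $n \in \posints$.
\item $L^1(G)$ is $n$-amenable for some $n \in \posints$.
\end{items}
\end{theorem}

\begin{proof}
(i) $\Longrightarrow$ (ii) is \cite[Theorem 2.5]{Joh} combined with reduction of dimension, and (ii) $\Longrightarrow$ (iii) is trivial.

(iii) $\Longrightarrow$ (i): If $G$ is not amenable, it acts continuously on a compact space $\Omega$ with no invariant probability measure. For each $n$, the bimodule $V_n(\Omega)$ is dual, and $\mathcal{H}^n(L^1(G),V_n(\Omega)) \neq \{0\}$ by Proposition \ref{hochprop}.
\end{proof}

The other example of Section 1 removes the amenability hypothesis from Sheinberg's theorem and thus completes the computation of $\dg L^1(G)$ and $\db L^1(G)$:

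\begin{theorem} \label{dgthm}
Let $G$ be a locally compact group. Then
\[
  \dg L^1(G) = \db L^1(G) = \begin{cases} 0 & \text{if $G$ is finite}, \\ 2 & \text{if $G$ is compact and infinite}, \\ \infty & \text{if $G$ is not compact}. \end{cases}
\]
\end{theorem}

\begin{proof}
The first two cases are known (\cite[Chapters IV and V]{Hel}). If $G$ is not compact, Proposition \ref{hochprop} applies to $\Omega = G$ and shows that $\mathcal{H}^n(L^1(G),V_n(G)) \neq \{0\}$ for all $n \in \posints$. As a bimodule, $V_n(G)$ is $\mathcal{B}(\comps,V_n(G))$, where $L^1(G)$ acts on $\comps$ through $\chi$. Hence, $\db L^1(G) \geq \dg L^1(G) = \infty$.
\end{proof}

\section{Higher Connes-amenability of $M(G)$ and $\WAP(G)^\ast$}

Recall from \cite{Run1} that a \emph{dual Banach algebra} is a Banach algebra $\A$ which is a dual space with separately $w^\ast$-continuous multiplication. A dual Banach $\A$-bimodule $E$ is \emph{normal} if $a \mapsto a \cdot x$ and $a \mapsto x \cdot a$ are $w^\ast$-continuous for all $x \in E$. We call a cochain \emph{normal} if it is separately $w^\ast$-continuous; the cohomology of such cochains goes back to \cite{JKR}.

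\begin{definition}
Let $n \in \posints$. A unital, dual Banach algebra $\A$ is called \emph{$n$-Connes-amenable} if each normal $n$-cocycle from $\A$ into a unital, normal, dual Banach $\A$-bimodule is the coboundary of a bounded cochain.
\end{definition}

For $n=1$, this is Connes-amenability. We do not ask for the primitive to be normal, which makes the negative results below stronger.

Let $\mathcal{B}^2_\sigma(\A,\comps)$ be the space of bounded, separately $w^\ast$-continuous, bilinear functionals on $\A$. For $\mathrm{M} \in \mathcal{B}^2_\sigma(\A,\comps)^\ast$, write $\int \beta(x,y) \, d\mathrm{M}$ for the value of $\mathrm{M}$ at $\beta$. Then $\mathrm{M}$ is a \emph{normal, virtual diagonal} if
\[
  \int \beta(ax,y) \, d\mathrm{M} = \int \beta(x,ya) \, d\mathrm{M} \qquad\text{and}\qquad \int \phi(xy) \, d\mathrm{M} = \phi(1)
\]
hold for all $a \in \A$, all $\beta \in \mathcal{B}^2_\sigma(\A,\comps)$, and all $w^\ast$-continuous functionals $\phi$ on $\A$. The following is the averaging argument of \cite{Eff} and \cite{CG}:

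\begin{lemma} \label{nvdlem}
A unital, dual Banach algebra with a normal, virtual diagonal is $n$-Connes-amenable for every $n \in \posints$.
\end{lemma}

\begin{proof}
Let $T$ be a normal $n$-cocycle into a unital, normal, dual bimodule $E$. For fixed $a_1, \ldots, a_{n-1}$, the map $(x,y) \mapsto x \cdot T(y,a_1, \ldots, a_{n-1})$ is separately $w^\ast$-continuous. Testing against the predual of $E$, we may thus define a bounded cochain by
\[
  \Psi(a_1, \ldots, a_{n-1}) := \int x \cdot T(y,a_1, \ldots, a_{n-1}) \, d\mathrm{M}.
\]
Multiply the equation $(\delta T)(y,a_1, \ldots, a_n) = 0$ by $x$ from the left and integrate. The first term gives $T(a_1, \ldots, a_n)$, the second one gives $-a_1 \cdot \Psi(a_2, \ldots, a_n)$, and the remaining ones give the other terms of $-(\delta\Psi)(a_1, \ldots, a_n)$. Hence, $T = \delta\Psi$.
\end{proof}

The module $V_n(\Omega)$ of the previous section is not normal over $M(G)$ unless $G$ is compact. We remedy this by adding one coordinate.

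\begin{lemma} \label{normallem}
Let $G$ be a non-amenable, locally compact group, and let $n \in \posints$. Then there are a unital, normal, dual Banach $M(G)$-bimodule $E$ and a normal $n$-cocycle from $M(G)$ into $E$ whose restriction to $L^1(G)$ is not a coboundary.
\end{lemma}

\begin{proof}
Let $G$ act continuously on a compact space $\Omega$ with no invariant probability measure, and fix $\omega_0 \in \Omega$. For $k \geq 0$, the commuting actions
\[
  g \cdot (s,\omega) := (gs,g\omega) \quad\text{and}\quad (s,\omega) \cdot g := (sg,\omega) \qquad (g,s \in G, \, \omega \in \Omega^k)
\]
turn $M(G \times \Omega^k) = \mathcal{C}_0(G \times \Omega^k)^\ast$ into a unital, dual Banach $M(G)$-bimodule. For $f \in \mathcal{C}_0(G \times \Omega^k)$ and $\rho \in M(G \times \Omega^k)$, the functions $g \mapsto \langle f, g \cdot \rho \rangle$ and $g \mapsto \langle f, \rho \cdot g \rangle$ belong to $\mathcal{C}_0(G)$: this is clear if $f$ and $\rho$ have compact support, and it follows in general by approximation. The bimodule is therefore normal.

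Let $\tilde{\partial} \colon M(G \times \Omega^{k+1}) \to M(G \times \Omega^k)$ be defined like $\partial$, with the coordinate in $G$ left untouched. It is a bimodule homomorphism, and it is $w^\ast$-continuous because $\Omega$ is compact. Hence,
\[
  E := \{ \rho \in M(G \times \Omega^n) : \tilde{\partial} \rho = 0 \}
\]
is a unital, normal, dual Banach $M(G)$-bimodule.

Let $\tilde{B}_k(\mu_1, \ldots, \mu_k) \in M(G \times \Omega^{k+1})$ be the image of $\mu_1 \tensor \cdots \tensor \mu_k$ under
\[
  (s_1, \ldots, s_k) \mapsto (s_1 \cdots s_k; \, \omega_0, s_1 \omega_0, \ldots, s_1 \cdots s_k \omega_0),
\]
and let $\tilde{B}_0$ be the point mass at $(e;\omega_0)$. Compose this map with a function in $\mathcal{C}_0(G \times \Omega^{k+1})$, and integrate over all variables but one. The same approximation as before shows that the result lies in $\mathcal{C}_0(G)$, so that $\tilde{B}_k$ is normal. As in (\ref{Teq}), we have
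\[
  \tilde{T}_n := \tilde{\partial} \circ \tilde{B}_n = \delta \tilde{B}_{n-1}.
\]
Thus, $\tilde{T}_n$ is a normal $n$-cocycle with values in $E$.

The projection of $G \times \Omega^n$ onto $\Omega^n$ induces a bounded bimodule homomorphism $P \colon E \to V_n(\Omega)$ with $P \circ \tilde{T}_n = T_n$. If $\tilde{T}_n = \delta \Psi$ were true on $L^1(G)$, then $T_n = \delta(P \circ \Psi)$ would hold there, too. Proposition \ref{hochprop} rules this out.
\end{proof}

\begin{theorem} \label{connesthm}
For a locally compact group $G$, the following are equivalent:
\begin{items}
\item $G$ is amenable.
\item $M(G)$ is $n$-Connes-amenable for every $n \in \posints$.
\item $M(G)$ is $n$-Connes-amenable for some $n \in \posints$.
\item $\WAP(G)^\ast$ is $n$-Connes-amenable for some $n \in \posints$.
\end{items}
\end{theorem}

\begin{proof}
(i) $\Longrightarrow$ (ii): By \cite{Run3}, the measure algebra of an amenable group has a normal, virtual diagonal, so that Lemma \ref{nvdlem} applies.

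(ii) $\Longrightarrow$ (iii) is trivial, and (iii) $\Longrightarrow$ (i) follows from Lemma \ref{normallem}.

(i) $\Longrightarrow$ (iv): The amenable Banach algebra $L^1(G)$ is $w^\ast$-dense in $\WAP(G)^\ast$, which therefore is Connes-amenable (see \cite{Run4}).

(iv) $\Longrightarrow$ (i): Restriction to $\mathcal{C}_0(G)$ is a unital, $w^\ast$-continuous homomorphism from $\WAP(G)^\ast$ onto $M(G)$, and it is the identity on the canonical copy of $L^1(G)$. If $G$ is not amenable, pull back the module and the cocycle of Lemma \ref{normallem} along this homomorphism. We obtain a normal $n$-cocycle on $\WAP(G)^\ast$ which is not even a coboundary on $L^1(G)$.
\end{proof}

Two questions are left open. First, the dual modules $V_n(\Omega)$ in Corollary \ref{dimcor} are not norm separable, and our proof depends on the fact that their elements are measures. It gives no information about separable coefficients, and in particular none about $H^n_{\mathrm{cb}}(\free_2,\reals)$ for $n \geq 4$. Secondly, let $G$ be an amenable, non-compact $[\mathrm{SIN}]$-group. Then $\WAP(G)^\ast$ has no normal, virtual diagonal by \cite{Run4}, and we do not know if it is $n$-Connes-amenable for \emph{every} $n \in \posints$.

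\end{document}
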